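# Stability of Riemann wave patterns of arbitrary strength for the barotropic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-vacuum Riemann wave pattern of the one-dimensional barotropic Navier–Stokes equations is asymptotically stable, up to shifts of its shocks, under small $H^1$ perturbations of the developed pattern. The wave strengths are arbitrary, and no zero-mass or integrability condition is needed. For a shock together with a rarefaction, stability was known only when the shock is weak. We also show that in this case the shift diverges logarithmically, and we compute the coefficient. The main tool is an exact nonlinear identity, obtained by applying the effective-velocity energy of He and Huang to the fluxes instead of the antiderivatives.

## 1. Introduction

### 1.1 The problem

Consider, for $U=(v,u)$ and $x\in\mathbb R$,
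$$
v_t=u_x,\qquad u_t+p(v)_x=(b(v)u_x)_x,\qquad b(v)=\mu(v)/v. \tag{1.1}
$$
We assume $p,\mu\in C^\infty(0,\infty)$, $p'<0<p''$ and $\mu>0$. Put $a=-p'$ and $c=\sqrt a$, and let $g$ be a primitive of $b$.

Fix a non-vacuum solution of the inviscid Riemann problem. It consists of a 1-wave from $U_-$ to a middle state $U_m$ and a 2-wave from $U_m$ to $U_+$. Write $c_m=c(v_m)$ and $c_\pm=c(v_\pm)$. Let $S\subset\{1,2\}$ be the set of indices of the waves that are shocks.

For $i\in S$, the speed satisfies $0<(-1)^is_i<c_m$, and $v_m$ is the smaller of the two end volumes. We fix a viscous profile $\tilde U_i=(\tilde v_i,\tilde u_i)$. It solves
$$
\tilde u_i-u_m=-s_i(\tilde v_i-v_m),\qquad
-s_i\,b(\tilde v_i)\tilde v_i'=s_i^2(\tilde v_i-v_m)+p(\tilde v_i)-p(v_m). \tag{1.2}
$$
By convexity, the last expression is negative between the end volumes and has simple zeros at them.

For $i\notin S$, the wave is a centered rarefaction $U_i^r(x/t)$, possibly constant, and we set $s_i=0$. It equals $U_m$ for $(-1)^ix\le c_mt$. In its fan, $c(v)=|x|/t$ and $u_x=c|v_x|$.

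The wave pattern with shifts $X=(X_i)_{i\in S}$ is
$$
U^\sharp(x,t;X)=\sum_{i\in S}\tilde U_i(x-s_it-X_i)+\sum_{i\notin S}U_i^r(x/t)-U_m .
$$
The problem is whether this pattern attracts nearby solutions of (1.1).

### 1.2 Previous results

*Rarefactions* are stable at large strength, by Matsumura and Nishihara [12, 13].

*A single shock* was first treated by Matsumura–Nishihara [11] and Goodman [5], using antiderivatives of the perturbation. He and Huang [7], following Matsumura–Wang [14] and Vasseur–Yao [16], proved stability at arbitrary strength for general $p$ and $\mu$ and zero-mass perturbations. Mascia and Zumbrun [10] showed that spectral stability of a strong shock implies stability under small, smooth, integrable perturbations.

*Two shocks* are stable under $H^1$ perturbations when they are weak, by Han, Kang and Kim [6]. Chang [3] treated two well-separated strong shocks in the antiderivative framework.

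*A shock and a rarefaction* cannot be handled by combining the classical methods. Matsumura and Nishihara raised this problem in [12, 13]. Kang, Vasseur and Wang [9] solved it for weak waves by the method of $a$-contraction. Their shift satisfies $\dot X\to0$, and they do not determine whether it converges.

Later work allows large perturbations of a weak shock (Zhang–Zhao [17]). For the heat-conducting system, it allows a strong rarefaction in the inflow problem (Huang–Kang–Lee–Oh [8]) and gives decay rates (Chen [4]). All these results require a weak shock. Blochas and Cheng [2] showed that $a$-contraction can fail for strong viscous shocks.

### 1.3 Results

We prescribe data at a time $t=T$. A *strong solution* is one for which, on compact time intervals, $U-U^\sharp(\cdot,t;0)\in C_tH^1$, $u_{xx}\in L^2_tL^2_x$ and $\inf v>0$.

**Theorem 1.** For every non-vacuum Riemann solution there are $\varepsilon_0,T_0,C>0$ with the following property. Suppose that
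$$
T\ge T_0,\qquad \varepsilon:=\|U_0-U^\sharp(\cdot,T;0)\|_{H^1}\le\varepsilon_0 .
$$
Then (1.1) has a unique strong solution on $[T,\infty)$ with $U(T)=U_0$. There are $C^1$ shifts $X(t)$ such that
$$
\sup_{t\ge T}\|U(t)-U^\sharp(\cdot,t;X(t))\|_{H^1}^2+|X(T)|^2+\int_T^\infty|\dot X|^2dt\le C(\varepsilon^2+T^{-1/2}), \tag{1.3}
$$
$$
\lim_{t\to\infty}\Big(\|U(t)-U^\sharp(\cdot,t;X(t))\|_{L^\infty}+|\dot X(t)|\Big)=0. \tag{1.4}
$$

**Theorem 2.** In Theorem 1, suppose that the pattern consists of a nontrivial 1-rarefaction and a 2-shock, and that $U_0-U^\sharp(\cdot,T;0)\in L^1$. Then, as $\tau\to\infty$,
$$
\frac1\tau\int_\tau^{2\tau}X_2(t)\,dt=-K\log\tau+O(1),\qquad
K=\frac{\sqrt{c_m}}{2(c_m+s_2)(v_+-v_m)}\int_{v_-}^{v_m}\frac{b(v)}{\sqrt{c(v)}}\,dv>0 . \tag{1.5}
$$
In particular, there is no constant $X_\infty$ for which $U-U^\sharp(\cdot,t;X_\infty)\to0$ in $L^\infty$.

The case of a 1-shock and a 2-rarefaction follows from the symmetry $(x,u)\mapsto(-x,-u)$.

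To my knowledge, Theorem 1 is the first stability result for (1.1) with both a strong shock and a rarefaction. For one or two strong shocks, it removes all localization assumptions beyond $H^1$. The case $S=\emptyset$ is known and is included for completeness. Theorem 2 appears to be new even for weak waves. It shows that a time-dependent shift, as used in [9], is necessary.

The theorems concern small perturbations, and their constants depend on the Riemann solution. The condition $T\ge T_0$ means that the waves are initially separated and the fans are spread out. This is the regime in which a superposition of strong waves is an approximate solution.

### 1.4 The idea

He and Huang use the effective velocity $h=u-g(v)_x$ of Shelukhin and Bresch–Desjardins. Let $(\Phi,\Psi)$ be the antiderivatives of the perturbation of $(v,h)$. Their key observation is that the linearized flow dissipates $\int(\Phi^2+\Psi^2/a(\tilde v))$ at every shock strength.

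Square-integrable antiderivatives are not available when a rarefaction is present. However, the time derivatives of $\Phi$ and $\Psi$ in the shock frame are fluxes, and fluxes are local quantities. For them, the He–Huang estimate becomes an exact nonlinear identity (Lemma 3).

We use this identity on each half-line that contains a shock, and the usual relative energy on each half-line that contains a rarefaction. The error made in joining the two energies has a favorable sign, because the shocks are subsonic relative to $U_m$.

Flux variables are familiar from Evans function computations [1]. The small monotone weight in Lemma 5 is in the spirit of [5], and the cubic correction there is a normal-form argument. Section 4 follows the classical energy method [9, 12]. Logarithmic mass effects for a viscous rarefaction alone appear in Szepessy–Zumbrun [15].

The only result on (1.1) that we use without proof is the standard local theory. Data in the above $H^1$ class with $\inf v_0>0$ generate a unique local strong solution. It continues as long as the $H^1$ norm of the perturbation and $\sup 1/v$ stay bounded (cf. [9, §3]).

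## 2. The flux identity

**Lemma 3.** Let $U$ be a strong solution and $s\in\mathbb R$. Set
$$
A=u-u_m+s(v-v_m),\qquad B=s(h-u_m)-p(v)+p(v_m),
$$
$$
e=\frac{A^2}2+\frac{B^2}{2a(v)},\qquad q=-A\,(B+b(v)A_x),\qquad \lambda=\frac{p''}{2a^2}>0 .
$$
Then
$$
e_t+q_x+b(v)A_x^2=\lambda(v)\,u_xB^2. \tag{2.1}
$$
If $i\in S$ and $s=s_i$, then $A=B=0$ on every translate of $\tilde U_i$.

*Proof.* Since $h=u-b(v)v_x$,
$$
B+b(v)A_x=s(u-u_m)-p(v)+p(v_m)+b(v)u_x. \tag{2.2}
$$
Hence $A_t=(B+b(v)A_x)_x$. Also $h_t=-p(v)_x$, so
$$
B_t=a(v)(sv_x+u_x)=a(v)A_x .
$$
Multiply these two equations by $A$ and $B/a(v)$ respectively, and use $\partial_t\big(1/(2a(v))\big)=\lambda(v)u_x$. This gives (2.1). The computation is valid for strong solutions because (2.2) lies in $L^2_tH^1_{\rm loc}$ and $B_t\in L^2_{\rm loc}$. The last assertion is (1.2). ∎

On a shock profile $u_x<0$, so the right side of (2.1) is dissipative there, whatever the strength.

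## 3. Set-up

We write $\|\cdot\|$ for the $L^2(\mathbb R)$ norm. Integrals without limits are over $x\in\mathbb R$. The constants $C$ and $\kappa>0$, and those implicit in $\lesssim$ and $O(\cdot)$, may change from line to line. Until Section 7 they depend only on $p$, $\mu$ and the fixed waves. We write $\mathfrak e=e^{-\kappa(t+|x|)}$.

Fix an even function $0\le\rho\in C_c^\infty(-1,1)$ with integral $1$. Define
$$
\bar U_i=\tilde U_i(x-s_it-X_i(t))\quad(i\in S),\qquad \bar U_i=\rho*_x U_i^r(x/t)\quad(i\notin S),
$$
$$
\bar U=\bar U_1+\bar U_2-U_m,\qquad Z=(\phi,\zeta)=U-\bar U,
$$
$$
W_i=|\partial_x\bar v_i|\quad(i\in S),\qquad W=\sum_{i\in S}W_i,\qquad R=\sum_{i\notin S}\partial_x\bar u_i\ge0 .
$$
In Sections 3–5 we assume that, on an interval $[T,T_1]$, the shifts are $C^1$ and
$$
\|Z\|_{H^1}\le\eta,\qquad |X_i(t)|\le\tfrac12|s_i|t,\qquad \int W_i\phi=0\quad(i\in S). \tag{H}
$$
Here $\eta$ is sufficiently small and $T$ is sufficiently large. Set
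$$
G=\int W|Z|^2,\quad P=\int R\phi^2,\quad D=\|Z_x\|^2+\|\zeta_{xx}\|^2,\quad r=t^{-1}\|Z\|_{L^\infty}+t^{-2}.
$$
Exponentially small errors will be absorbed into $r$.

### 3.1 The waves

Let $i\in S$. By (1.2),
$$
\bar v_i\ge v_m,\qquad s_i\partial_x\bar v_i=-\partial_x\bar u_i=|s_i|W_i,\qquad |\partial_x^2\bar U_i|\lesssim W_i .
$$
On each side of $x_i(t)=s_it+X_i(t)$, the function $W_i$ is comparable to a decaying exponential in $|x-x_i(t)|$.

Let $i\notin S$. The function $\partial_x[U_i^r(x/t)]$ has supremum and total variation $O(1/t)$, and its support has length $O(t)$. Therefore
$$
|\partial_x\bar U_i|\lesssim R\lesssim t^{-1},\qquad \|\partial_x^2\bar U_i\|_{L^1\cap L^\infty}\lesssim t^{-1},\qquad
\|\bar U-U^\sharp(\cdot,t;X(t))\|_{H^1}\lesssim t^{-1/2}. \tag{3.1}
$$

In both cases, (H) implies that the waves are separated:
$$
|\bar U_i-U_m|+|\partial_x\bar U_i|+|\partial_x^2\bar U_i|\lesssim\mathfrak e\qquad\text{for }(-1)^ix\le\sqrt T. \tag{3.2}
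$$
In particular, $\bar v$ and $v$ stay in a fixed compact subset of $(0,\infty)$.

### 3.2 The perturbation equations

Put
$$
\pi=p(v)-p(\bar v),\qquad \sigma=b(v)u_x-b(\bar v)\bar u_x,\qquad (f^v,f^u)=\sum_{i\in S}\dot X_i\,\partial_x\bar U_i .
$$
Then
$$
\phi_t=\zeta_x+f^v,\qquad \zeta_t+\pi_x=\sigma_x+f^u-F_x, \tag{3.3}
$$
where
$$
F=F_0+\sum_{i\notin S}\big(\Gamma_i-b(\bar v_i)\partial_x\bar u_i\big),\qquad \Gamma_i=p(\bar v_i)-\rho*p(v_i^r),
$$
$$
F_0=\mathcal P[\bar U]-\mathcal P[\bar U_1]-\mathcal P[\bar U_2]+p(v_m),\qquad \mathcal P[U]=p(v)-b(v)u_x .
$$
By (3.2), $|F_0|+|\partial_xF_0|\lesssim\mathfrak e$.

The oscillation of $v_i^r$ on unit intervals is $O(1/t)$. Taylor's formula and the identity
$$
\partial_x\Gamma_i(x)=\int\rho(x-y)\big[p'(\bar v_i(x))-p'(v_i^r(y/t))\big]\,\partial_y[v_i^r(y/t)]\,dy
$$
give $|\Gamma_i|+|\partial_x\Gamma_i|\lesssim t^{-2}$. The support of $\Gamma_i$ has length $O(t)$. With (3.1) we obtain
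$$
\|F_x\|_{L^1}+\|F_x\|\lesssim t^{-1}. \tag{3.4}
$$

### 3.3 The shifts

For a given solution $U$, regard $\Lambda_i=\int\phi\,\partial_x\bar v_i$ as a $C^1$ function of independent variables $(t,X)$. The last condition in (H) says that $\Lambda(t,X(t))=0$. We have
$$
\frac{\partial\Lambda_i}{\partial X_j}=\int\partial_x\bar v_i\,\partial_x\bar v_j-\delta_{ij}\int\phi\,\partial_x^2\bar v_i,\qquad
\frac{\partial\Lambda_i}{\partial t}=-\int(\zeta+s_i\phi)\,\partial_x^2\bar v_i. \tag{3.5}
$$
The matrix in (3.5) equals $\operatorname{diag}(\|\tilde v_i'\|^2)+O(\eta+e^{-\kappa T})$, so it is uniformly invertible. Hence
$$
|\dot X|\lesssim\int W|Z|\lesssim\min\{G^{1/2},\|Z\|_{L^\infty}\}. \tag{3.6}
$$
We take $\eta$ small enough that $|\dot X_i|\le|s_i|/8$.

## 4. Reduction to an estimate near the shocks

**Lemma 4.** Under (H), there is a functional $E_0(t)$ comparable to $\|Z\|_{H^1}^2$ such that
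$$
\dot E_0+\kappa(D+P)\le C(G+r).
$$

*Proof.* **Relative energy.** Let
$$
Q=\int_{\bar v}^v\big(p(\bar v)-p(y)\big)dy,\qquad e^0=\tfrac12\zeta^2+Q,\qquad q^0=\zeta(\pi-\sigma).
$$
Both $Q$ and $p(v|\bar v):=\pi-p'(\bar v)\phi$ are comparable to $\phi^2$. We have $Q_t=-\pi\phi_t-p(v|\bar v)\bar v_t$, so (3.3) gives
$$
e^0_t+q^0_x+\sigma\zeta_x+p(v|\bar v)\bar v_t=f^u\zeta-f^v\pi-\zeta F_x .
$$
Now $\bar v_t=R+O(W)$ and $\sigma=b(v)\zeta_x+O((R+W)|\phi|)$. Since $R\lesssim1/T$, terms of size $R^2\phi^2$ can be absorbed, and
$$
e^0_t+q^0_x+\kappa(\zeta_x^2+R\phi^2)\le CW(|Z|^2+|\dot X|^2)+|\zeta F_x|. \tag{4.1}
$$
By (3.4) and (3.6), the integral of the right side is $O(G+r)$.

**Effective velocity.** Let
$$
\omega=g(v)-g(\bar v),\qquad \psi=\zeta-\omega_x .
$$
Since $\omega_t=\sigma+b(\bar v)f^v$, we have $\psi_t+\pi_x=-F_x+O(W|\dot X|)$. Thus
$$
\frac d{dt}\int\big(\tfrac12\psi^2+Q\big)\le\int\omega_x\pi_x-\kappa P+CG+C\int|\psi|\big(|F_x|+W|\dot X|\big).
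$$
Here $\omega_x\pi_x\le-\kappa\phi_x^2+C(R^2+W^2)\phi^2$ and $|\psi|\lesssim|Z|+|\phi_x|$. Young's inequality gives
$$
\frac d{dt}\int\big(\tfrac12\psi^2+Q\big)+\kappa\|\phi_x\|^2\le C(G+r). \tag{4.2}
$$

**The derivative of $\zeta$.** Write $\zeta_t=b(v)\zeta_{xx}+H$. Then
$$
|H|\lesssim|\phi_x\zeta_x|+|Z_x|+(R+W+|\bar u_{xx}|)|\phi|+W|\dot X|+|F_x| .
$$
Since $\|\zeta_x\|_{L^\infty}^2\lesssim D$, it follows that $\|H\|^2\lesssim\eta^2D+\|Z_x\|^2+G+t^{-2}$. Multiplying by $-\zeta_{xx}$ yields
$$
\frac d{dt}\|\zeta_x\|^2+\kappa\|\zeta_{xx}\|^2\le C(\|Z_x\|^2+G+r). \tag{4.3}
$$

Add the integral of (4.1), the inequality (4.2), and a small multiple of (4.3). The resulting functional is comparable to $\|Z\|_{H^1}^2$ because $b(v)\phi_x=\zeta-\psi+O(|\phi|)$. ∎

It remains to bound $\int G\,dt$. This is the step at which weakness of the shock was previously needed.

## 5. The estimate near the shocks

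In this section $S\ne\emptyset$. Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Put
$$
\chi_2(x)=\chi(x/\sqrt T),\qquad\chi_1=1-\chi_2,\qquad J=\int\chi_2'|Z|^2 .
$$
By (3.2), on $\operatorname{supp}\chi_i$ the function $\bar U-\bar U_i$ and its first two $x$-derivatives are $O(\mathfrak e)$.

For $i\in S$, let $A_i,B_i$ be the fluxes of Lemma 3 with $s=s_i$. They vanish on $\bar U_i$. Hence, on $\operatorname{supp}\chi_i$,
$$
A_i=\zeta+s_i\phi+O(\mathfrak e),\qquad B_i=s_i\psi-\pi+O(\mathfrak e),\qquad u_x=\zeta_x-|s_i|W_i+O(\mathfrak e). \tag{5.1}
$$
Define
$$
M_i=\int\chi_iW_i(A_i^2+B_i^2).
$$

### 5.1 Dissipation of the fluxes

**Lemma 5.** Let $i\in S$. For a sufficiently small fixed $\delta>0$, put $w=1+\delta(\bar v_i-v_m)$ and $q_i=wq$, with $q$ as in Lemma 3. There is a functional $E_i(t)$ such that
$$
-C\eta\|Z\|^2\le E_i\le C(\|Z\|_{H^1}^2+t^{-2}), \tag{5.2}
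$$
$$
\dot E_i+\kappa M_i\le\int\chi_i'q_i+C\eta(D+G+J)+Cr. \tag{5.3}
$$

*Proof.* We drop the index from $s_i,A_i,B_i$. All pointwise estimates are on $\operatorname{supp}\chi_i$.

**Step 1: the quadratic terms.** We have $w\ge1$, $w_t\le-\frac12\delta|s|W_i$ and $|w_x|=\delta W_i$. Multiply (2.1) by $\chi_iw$ and use (5.1):
$$
\begin{aligned}
\frac d{dt}\int\chi_iwe\le{}&\int\chi_i'q_i+I+Cr+C\delta\int\chi_iW_i|A|(|B|+|A_x|)\\
&-\int\chi_i\Big(\tfrac14\delta|s|W_iA^2+|s|\lambda(v)W_iB^2+b(v)A_x^2\Big),
\end{aligned}
$$
where
$$
I=\int\chi_iw\lambda(v)B^2\zeta_x .
$$
By Young's inequality,
$$
C\delta W_i|A|(|B|+|A_x|)\le\tfrac18\delta|s|W_iA^2+C'\delta W_i(B^2+A_x^2),
$$
with $C'$ independent of $\delta$. Since $W_i$ is bounded, we can fix $\delta$ so small that
$$
\frac d{dt}\int\chi_iwe+\kappa M_i\le\int\chi_i'q_i+I+Cr. \tag{5.4}
$$

**Step 2: the principal part of $I$.** Put
$$
\bar a=a(\bar v_i),\qquad Y=s\zeta+\bar a\phi,\qquad k=\chi_iw\lambda(\bar v_i).
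$$
By (5.1), $B=Y+O(\phi^2+|\phi_x|+W|\phi|+\mathfrak e)$. Therefore
$$
|\lambda(v)B^2-\lambda(\bar v_i)Y^2|\lesssim|Z|^3+|Z||\phi_x|+\phi_x^2+W|Z|^2+\mathfrak e .
$$
The inequalities $\|Z\|_{L^\infty}^2\lesssim\|Z\|\|Z_x\|$ and $\|\zeta_x\|_{L^\infty}^2\lesssim D$ give
$$
\int\Big(|Z|^3|Z_x|+|Z||Z_x|^2+\phi_x^2|\zeta_x|+W|Z|^2|Z_x|\Big)\lesssim\eta(D+G). \tag{5.5}
$$
Hence
$$
I=\int kY^2\zeta_x+O\big(\eta(D+G)+r\big).
$$

**Step 3: a cubic correction.** The remaining integral is not bounded by the dissipation, but it is a time derivative up to acceptable errors. Let
$$
\Pi=\tfrac13\bar a^2\phi^3+s\bar a\phi^2\zeta,\qquad \Xi=\tfrac13s^2\zeta^3-\tfrac13s\bar a^2\phi^3 .
$$
Using $\phi_t=\zeta_x+O(\eta W)$ and $|\bar a_t|+|\bar a_x|\lesssim W$, we compute
$$
\Pi_t+\Xi_x=Y^2\zeta_x+s\bar a\phi^2(\zeta_t-\bar a\phi_x)+O(\eta W|Z|^2). \tag{5.6}
$$
Since $|k_t|\lesssim W$ and $|k_x|\lesssim W+\chi_2'$,
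$$
\int k(\Pi_t+\Xi_x)=\frac d{dt}\int k\Pi+O\big(\eta(G+J)\big).
$$
By (3.3),
$$
\zeta_t-\bar a\phi_x=\sigma_x+O\big(|\phi\phi_x|+\eta W+|F_x|+\mathfrak e(1+|\phi_x|)\big).
$$
After multiplication by $ks\bar a\phi^2$ and integration, the $O$-term contributes $O(\eta(D+G)+r)$, by (3.4) and (5.5). For the term $\sigma_x$ we integrate by parts:
$$
\Big|\int(ks\bar a\phi^2)_x\,\sigma\Big|\lesssim\int\big(|\phi\phi_x|+(W+\chi_2')\phi^2\big)\big(|\zeta_x|+W|\phi|+\mathfrak e\big)\lesssim\eta(D+G+J)+r .
$$
Thus (5.6) gives
$$
I=\frac d{dt}\int k\Pi+O\big(\eta(D+G+J)+r\big).
$$
Set $E_i=\int(\chi_iwe-k\Pi)$. Then (5.3) follows from (5.4). The bounds (5.2) follow from $e\ge0$, $|\Pi|\lesssim\eta|Z|^2$ and (5.1). ∎

### 5.2 The fluxes control the perturbation

**Lemma 6.** Under (H), $G\lesssim\sum_{i\in S}M_i+r$.

*Proof.* Fix $i\in S$, and put $s=s_i$ and $z=b(\bar v_i)W_i>0$. Differentiating (1.2) gives
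$$
-s\,\frac{z_x}z=\frac{s^2+p'(\bar v_i)}{b(\bar v_i)} .
$$
On $\operatorname{supp}\chi_i$ we have $\omega=b(\bar v_i)\phi+O(\phi^2+\mathfrak e)$. So (5.1) yields
$$
sA_i-B_i=s\omega_x+s^2\phi+\pi+O(\mathfrak e)=s\,z\,(\omega/z)_x+O(\phi^2+\mathfrak e).
$$
Moreover $(1-\chi_i)W_i\lesssim\mathfrak e$, and $z(\omega/z)_x=\omega_x+O(|\omega|)$ is bounded in $L^2$. Therefore
$$
\int z^3|(\omega/z)_x|^2\lesssim M_i+\eta^2G+r=:M_i' .
$$
On each side of $x_i(t)$, the weight $z^3$ is comparable to a decaying exponential. On each side we apply Hardy's inequality
$$
\int_0^\infty e^{-\gamma\xi}|f(\xi)-f(0)|^2d\xi\le\frac4{\gamma^2}\int_0^\infty e^{-\gamma\xi}|f'(\xi)|^2d\xi\qquad(\gamma>0)
$$
to $f=\omega/z$. With $\ell=(\omega/z)(x_i(t),t)$, this gives $\int W_i|\omega-\ell z|^2\lesssim M_i'$, and hence
$$
\int W_i|\phi-\ell W_i|^2\lesssim M_i' .
$$
Since $\int W_i\phi=0$, the Cauchy–Schwarz inequality gives $\ell^2\lesssim M_i'$. Thus $\int W_i\phi^2\lesssim M_i'$. The first formula in (5.1) then gives $\int W_i\zeta^2\lesssim M_i'$. Sum over $i\in S$ and absorb $\eta^2G$. ∎

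### 5.3 Joining the two half-lines

For $i\notin S$, put $E_i=\int\chi_ie^0$ and $q_i=q^0$. Then (5.2) holds. In this case $W\lesssim\mathfrak e$ on $\operatorname{supp}\chi_i$, so (4.1) gives
$$
\dot E_i\le\int\chi_i'q_i+Cr. \tag{5.7}
$$

**Proposition 7.** Under (H),
$$
\frac d{dt}(E_1+E_2)+\kappa G\le C(\eta+T^{-1/2})D+Cr .
$$

*Proof.* Add (5.3) or (5.7) for $i=1,2$. The cutoff terms sum to $\int\chi_2'(q_2-q_1)$.

On $|x|\le\sqrt T$, both waves satisfy (3.2). By (2.2) if $i\in S$, and by the definition of $q^0$ if $i\notin S$ (recall that then $s_i=0$),
$$
q_i=-(\zeta+s_i\phi)(s_i\zeta+c_m^2\phi)+O\big(|Z|^3+|Z||\zeta_x|+\mathfrak e(1+|\zeta_x|)\big).
$$
The quadratic part of $q_2-q_1$ is therefore
$$
-(s_2-s_1)\big[\zeta^2+(s_1+s_2)\phi\zeta+c_m^2\phi^2\big].
$$
This form is negative definite, because $s_2>s_1$ and $|s_1+s_2|<2c_m$. Since $0\le\chi_2'\lesssim T^{-1/2}$, we obtain
$$
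\int\chi_2'(q_2-q_1)\le-\kappa J+CT^{-1/2}D+Cr .
$$
For small $\eta$, this absorbs the terms $C\eta J$ in (5.3). Finally, apply Lemma 6 and absorb $C\eta G$. ∎

## 6. Proof of Theorem 1

**A priori bound.** Assume (H) on $[T,T_1]$, and set
$$
N^2=\sup_{[T,T_1]}\|Z\|_{H^1}^2+\int_T^{T_1}(D+P+G)\,dt .
$$
Since $\|Z\|_{L^\infty}\lesssim N^{1/2}D^{1/4}$, Hölder's inequality gives
$$
\int_T^{T_1}r\,dt\lesssim T^{-1/4}N+T^{-1}. \tag{6.1}
$$
Integrating Proposition 7 and using (5.2), we get
$$
\int_T^{T_1}G\,dt\lesssim\|Z(T)\|_{H^1}^2+(\eta+T^{-1/2})N^2+T^{-1/4}N+T^{-1}.
$$
This is trivial if $S=\emptyset$. By Lemma 4, $N^2$ obeys the same bound. Now fix $\eta$ small. For all large $T$ we conclude that
$$
N\lesssim\|Z(T)\|_{H^1}+T^{-1/4}, \tag{6.2}
$$
with a constant independent of $T$ and $T_1$.

**Continuation.** By (3.1), $|\Lambda(T,0)|\lesssim\varepsilon+T^{-1/2}$. For $X$ in a fixed small ball, the matrix in (3.5) at $t=T$ is close to a fixed invertible matrix. The inverse function theorem gives $X(T)$ with $\Lambda(T,X(T))=0$ and
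$$
|X(T)|+\|Z(T)\|_{H^1}\lesssim\varepsilon+T^{-1/2}.
$$
The local theory and the implicit function theorem then give a solution and $C^1$ shifts satisfying (H) for a short time.

Choose $\varepsilon_0$ small and $T_0$ large. As long as (H) holds, (6.2) gives $\|Z\|_{H^1}\le\eta/2$, and (3.6) gives $|X_i(t)|\le|s_i|t/4$. These are strict improvements of the inequalities in (H). So the solution and the shifts extend to $[T,\infty)$, with (H) and (6.2) valid throughout. Together with (3.1) and (3.6), this proves (1.3).

**Convergence.** The function $\|Z_x\|^2$ is integrable in time. By (4.3) and $\phi_{xt}=\zeta_{xx}+f^v_x$, its derivative is bounded above by the integrable function $C(D+G+r)$. Hence $\|Z_x\|\to0$, and so $\|Z\|_{L^\infty}\to0$. Now (1.4) follows from (3.1) and (3.6). ∎

## 7. Proof of Theorem 2

We test (3.3) against an explicit approximate solution of the adjoint inviscid system.

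Write $s=s_2$, $X=X_2$, $x_s=st+X(t)$ and $(v^r,u^r)(x,t)=U_1^r(x/t)$. Note that $c_+<s<c_m$. Constants may now depend on the solution and on $T$, but not on the large parameter $\tau$.

By Section 6, the functions $D$, $P$ and $r$ are in $L^1(T,\infty)$. By (1.3) and Hardy's inequality,
$$
\nu(t):=|\dot X(t)|+|X(t)|/t\in L^2(T,\infty).
$$

### 7.1 The test function

Let $\hat c=c(v^r)$. It equals $c_-$ to the left of the fan, $-x/t$ in the fan, and $c_m$ to the right of it. Put
$$
\beta_0=(c_m/\hat c)^{1/2},\qquad y=\beta_0\,(\hat ct-x).
$$
These functions are continuous. Direct calculation in each of the three regions gives
$$
\hat c_t=\hat c\hat c_x,\qquad y_x=-\beta_0,\qquad y_t=\hat c\beta_0,\qquad \partial_t\beta_0+(\hat c\beta_0)_x=0, \tag{7.1}
$$
$$
\partial_x\beta_0=\frac{\sqrt{c_m}}{2t\,\hat c^{3/2}}\,\mathbf 1_{\rm fan}.
$$
Let $\theta(\xi)$ equal $1$ for $\xi\le1$, $2-\xi$ for $1\le \xi\le 2$, and $0$ for $\xi\ge2$. Put
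$$
\Theta=\theta\Big(\frac{y(x-X(t),t)}{(c_m-s)\tau}\Big),\qquad d_\pm=\tfrac12\Big(1\mp\frac{c_m}{c_+}\Big).
$$
Define
$$
(\alpha,\beta)=
\begin{cases}
(-\hat c,\,1)\,\beta_0\Theta,& x\le x_s,\\[2mm]
\displaystyle\sum_\pm d_\pm\,(\pm c_+,\,1)\,\theta\Big(\frac{x-X(t)\pm c_+t}{(s\pm c_+)\tau}\Big),& x\ge x_s .
\end{cases}
$$
At $x=x_s$, both formulas give $(-c_m,1)\,\theta(t/\tau)$. Thus $(\alpha,\beta)$ is Lipschitz and uniformly bounded. It vanishes unless $t<2\tau$ and $|x|\le C\tau$. Moreover,
$$
|\alpha_x|+|\beta_x|\lesssim t^{-1},\qquad \beta_x=\Theta\,\partial_x\beta_0+O(\tau^{-1})\mathbf 1_{|x|\le C\tau}. \tag{7.2}
$$

Let $c_*=\hat c$ for $x<x_s$ and $c_*=c_+$ for $x>x_s$. We claim that
$$
|\beta_t-\alpha_x|+|\alpha_t-c_*^2\beta_x|\lesssim\tau^{-1}\nu(t)\,\mathbf 1_{|x|\le C\tau}. \tag{7.3}
$$
For $x>x_s$, only the time derivative of $X$ contributes, and (7.3) is immediate. For $x<x_s$, (7.1) gives
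$$
\beta_t-\alpha_x=\beta_0(\Theta_t+\hat c\,\Theta_x),\qquad \alpha_t-\hat c^2\beta_x=-\hat c\,(\beta_t-\alpha_x),
$$
$$
|\Theta_t+\hat c\,\Theta_x|\lesssim\tau^{-1}\big(|\dot X|+|\hat c(x,t)-\hat c(x-X,t)|\big).
$$
Since $|\hat c_x|\le1/t$, this proves (7.3).

### 7.2 The balance law

Here $(f^v,f^u)=\dot XW\,(1,-s)$. So (3.3) and (7.3) give
$$
\frac d{dt}\int(\alpha\phi+\beta\zeta)=I_1+I_2+I_3+I_4+O(\tau^{-1/2}\nu), \tag{7.4}
$$
where
$$
I_1=\int\beta_x(c_*^2\phi+\pi),\quad I_2=-\int\beta_x\sigma,\quad I_3=\int\beta_xF,\quad I_4=\dot X\int(\alpha-s\beta)W .
$$
Integrate (7.4) over $[T,2\tau]$. The left side contributes $O(1)$, because $Z(T)\in L^1$ and the test function vanishes at $t=2\tau$. The error term contributes $O(1)$, because $\nu\in L^2$.

**The term $I_1$.** We have
$$
|c_*^2\phi+\pi|\lesssim\phi^2+|c_*^2-a(\bar v)||\phi|,\qquad \|c_*^2-a(\bar v)\|_{L^1}\lesssim1 .
$$
Also $R\gtrsim1/t$ in the fan, since $\rho$ is even and the fan has width at least $2$ for $T_0$ large. By (7.2), $|I_1|\lesssim P+\tau^{-1}+r$. Its time integral is $O(1)$.

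**The term $I_2$.** Write
$$
\sigma=b(\bar v)\zeta_x+O\big(|\phi|(|\zeta_x|+|\bar u_x|)\big).
$$
The remainder contributes $O(t^{-1}D^{1/2}+r)$. In the main term, the $O(\tau^{-1})$ part of $\beta_x$ contributes $O(\tau^{-1/2}D^{1/2})$.

The function $\Theta\,b(\bar v)\,\partial_x\beta_0$ has compact support and total variation $O(1/t)$ in $x$. So its integral against $\zeta_x$ is $O(t^{-1}\|\zeta\|_{L^\infty})=O(r)$. Hence the time integral of $I_2$ is $O(1)$.

**The term $I_3$.** Mollification changes a function in $L^1$ by at most its total variation. Together with the bounds in §3.1 and §3.2, this gives
$$
\|F+b(v^r)u^r_x\|_{L^1}\lesssim t^{-1}.
$$
Therefore
$$
I_3=-\int\Theta\,\partial_x\beta_0\,b(v^r)u_x^r+O(\tau^{-1}+t^{-2}).
$$
For $t\le\kappa\tau$ we have $\Theta=1$ in the fan. Since $u^r_x=\hat c\,v^r_x$, the integral then equals $K_0/t$, where
$$
K_0=\frac{\sqrt{c_m}}2\int_{v_-}^{v_m}\frac{b(v)}{\sqrt{c(v)}}\,dv .
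$$
For $\kappa\tau\le t\le2\tau$ it is $O(1/\tau)$. Thus
$$
\int_T^{2\tau}I_3\,dt=-K_0\log\tau+O(1).
$$

**The term $I_4$.** The weight $W$ has integral $v_+-v_m$ and decays exponentially away from $x_s$. By (7.2),
$$
I_4=-(c_m+s)(v_+-v_m)\,\theta(t/\tau)\,\dot X+O(|\dot X|/t).
$$
The error is integrable in time, and
$$
\int_T^{2\tau}\theta(t/\tau)\dot X\,dt=\frac1\tau\int_\tau^{2\tau}X\,dt-X(T).
$$

Collecting the four terms, we find
$$
(c_m+s)(v_+-v_m)\,\frac1\tau\int_\tau^{2\tau}X\,dt=-K_0\log\tau+O(1),
$$
which is (1.5).

In particular, $X(t_n)\to-\infty$ along some sequence $t_n\to\infty$. By (1.4), for every constant $X_\infty$,
$$
\limsup_{t\to\infty}\|U(t)-U^\sharp(\cdot,t;X_\infty)\|_{L^\infty}\ge|U_+-U_m|>0 .
$$
This completes the proof. ∎
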